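\documentclass[a4paper]{amsart}

\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}

\title{Isometric embeddings of length surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

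\begin{document}

\begin{abstract}
We determine which length metrics on a compact orientable surface are induced by a topological embedding in $\R^3$. They are exactly those whose $2$-rectifiable subsets have Euclidean tangent norms almost everywhere. No assumption is made on curvature, area or Hausdorff dimension. For such a metric on a closed surface, the isometric embeddings are residual in a natural space of short maps.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the theorem of Nash \cite{Nash} and Kuiper \cite{Kuiper}, every Riemannian metric on a compact orientable surface is the intrinsic metric of a $C^1$ surface in $\R^3$. Burago and Zalgaller \cite{BZ} proved the analogous statement for polyhedral metrics, and Burago \cite{Burago70} treated metrics of bounded integral curvature.

The embedding problem makes sense with no regularity at all. By a \emph{length surface} we mean a compact connected surface $X$ with a length metric $d$ which induces its topology. An \emph{isometric embedding} is a topological embedding $f:X\to\R^N$ such that
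\begin{equation}\label{e:iso}
\ell(f\circ\gamma)=\ell(\gamma)\quad\text{for every curve }\gamma:[0,1]\to X.
\end{equation}
It identifies $X$ with the surface $f(X)$ in its intrinsic metric. Which length surfaces can be embedded isometrically in $\R^3$?

One obstruction is well known. By Rademacher's theorem, an open subset of a normed plane has a length-preserving map to $\R^N$ only if the norm is Euclidean; see \cite{Petrunin,LeDonne}. In the positive direction, the constructions of Nash and of Gromov \cite[\S 2.4.11]{Gromov} can be iterated when the metric is given as a monotone limit of regular ones. Le Donne \cite{LeDonne} embedded $n$-dimensional sub-Riemannian manifolds in $\R^{2n+1}$ in this way. For intrinsic isometries, a class of length-preserving maps which need not be injective, there is the following criterion.

\begin{theorem}[Petrunin \cite{Petrunin}]
A compact metric space has an intrinsic isometry to $\R^n$ if and only if it is an inverse limit of Euclidean $n$-polyhedra under short maps.
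\end{theorem}

These results do not say how to find regular approximations from below for a given metric. We show that for orientable surfaces the obstruction coming from Rademacher's theorem is the only one, and that three dimensions always suffice.

The proof has three parts. First we construct almost isometric maps into $\R^N$, with $N$ large. A convexity argument allows us to work on average with respect to one measure at a time, and then Nash's spirals need only be added on finitely many disjoint compact sets. The main point is to extend a chart from a rectifiable set, which may be totally disconnected, with almost no increase of its Lipschitz constant. Secondly, we show that a strictly short map on any closed length surface almost factors through a smooth Riemannian surface. Here we combine Tutte's drawings of planar graphs \cite{Tutte} with the idea, used by Petrunin and Stadler \cite{PS}, that minimizing maps of graphs span surfaces of nonpositive curvature. Thirdly, we turn a short map of this smooth surface into a short embedding, so that the Nash--Kuiper theorem applies. The limit is taken by applying Baire's theorem to open sets of approximate isometries, as Kirchheim, Spadaro and Sz\'ekelyhidi \cite{KSS} did for Riemannian manifolds.

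\section{Statement of the main results}

Let $A\subset\R^2$ be compact and $g:A\to X$ Lipschitz. By a theorem of Kirchheim \cite{Kirchheim}, for a.e.\ $a\in A$ there is a unique seminorm $\md g(a)$ on $\R^2$ with
\[
d(g(z),g(a))=\md g(a)(z-a)+o(|z-a|),\qquad z\in A.
\]

\begin{definition}
We say that $X$ has \emph{Euclidean tangents} if, for every such $g$, the seminorm $\md g(a)$ satisfies the parallelogram law for a.e.\ $a\in A$.
\end{definition}

Equivalently, the approximate tangent norms of every $2$-rectifiable subset of $X$ are Euclidean almost everywhere. This is the Lipschitz version of property (ET) of Lytchak and Wenger \cite{LW}. Its relation to infinitesimal Hilbertianity of length surfaces is studied by Lytchak and Soultanis \cite{LytchakSoultanis}.

\begin{theorem}[Embedding]\label{t:main}
For an orientable length surface $X$, with or without boundary, the following are equivalent:
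\begin{itemize}
\item[(a)] $X$ has Euclidean tangents;
\item[(b)] some map from $X$ to a Hilbert space preserves the length of all rectifiable curves;
\item[(c)] $X$ has an isometric embedding in $\R^3$.
\end{itemize}
\end{theorem}

In particular, an orientable length surface which can be realized in some $\R^N$ can be realized in $\R^3$.

The embeddings are obtained as typical elements of a space of maps. Call a map \emph{short} if it is $1$-Lipschitz, and a \emph{near-homeomorphism} if it is a uniform limit of homeomorphisms. For $X$ closed, let $\cA$ be the set of short maps $X\to\R^3$ which are near-homeomorphisms onto some smooth closed surface $M\subset\R^3$. Let $\overline{\cA}$ be its closure in the uniform norm.

\begin{theorem}[Typical embeddings]\label{t:typical}
Let $X$ be a closed orientable length surface with Euclidean tangents. Then $\cA$ is not empty, and the isometric embeddings form a residual subset of $\overline{\cA}$.
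\end{theorem}

Thus every short homeomorphism from $X$ onto a smooth surface in $\R^3$ is a uniform limit of isometric embeddings.

Our last result is a step in the proof. It needs neither orientability nor Euclidean tangents.

\begin{theorem}[Factorization]\label{t:factor}
Let $X$ be a closed length surface, $F:X\to\R^N$ a map with $\Lip F<1$, and $\rho>0$. There are a smooth closed Riemannian surface $S$, a short near-homeomorphism $\pi:X\to S$ and a smooth short map $G:S\to\R^N$ such that $|G\circ\pi-F|<\rho$.
\end{theorem}

\section{Almost isometric maps}

Until \S\ref{ss:end}, $X$ is a closed length surface. It is a geodesic space. We write $|\gamma'|$ for the metric speed of a curve and $\Gamma_\Lambda$ for the compact space of $\Lambda$-Lipschitz curves $[0,1]\to X$. The function
\[
\lip F(x):=\inf_{r>0}\Lip\big(F|_{B(x,r)}\big)
\]
is upper semicontinuous. We use the following standard facts.
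\begin{itemize}
\item[(a)] If $\limsup_{y\to x}|F(y)-F(x)|/d(x,y)\le L$ at every point $x$ of an open set, then $\lip F\le L$ on that set. If the set is $X$, then $\Lip F\le L$.
\item[(b)] For $\eta,r>0$ there is a smooth nonincreasing $\chi:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and to $0$ on $[r,\infty)$, with $t|\chi'(t)|\le\eta$. We call it a \emph{logarithmic cut-off}. Replacing $F$ by $F+\chi(d(\cdot,x))(F(x)-F)$ makes a Lipschitz map constant near $x$. The change in the map and the increase in its Lipschitz constant are as small as we wish.
\item[(c)] For every continuous map of the graph $K_{3,3}$ to the plane, there are two edges with no common vertex whose images meet \cite{vanKampen}.
\end{itemize}

\subsection{Stable lower bounds on length}

\begin{definition}\label{d:L}
A continuous map $F$ from $X$ to a Euclidean space belongs to $\cL_\eps$ if there is $\rho>0$ such that
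\[
\ell(c)\ge d(\gamma(0),\gamma(1))-\eps
\]
for all curves $\gamma$ in $X$ and $c$ in the target with $|c-F\circ\gamma|\le\rho$.
\end{definition}

This condition is open in the uniform norm. A short map which lies in $\cL_\eps$ for every $\eps>0$ satisfies \eqref{e:iso}, as one sees by applying the definition to the subarcs of $\gamma$.

\subsection{Reduction to curves of bounded length}

\begin{lemma}\label{l:bounded}
For all $\eps,s>0$ there is $\Lambda$ with the following property. If $F:X\to\R^N$ is short and
\begin{equation}\label{e:bounded}
\ell(F\circ\gamma)>d(\gamma(0),\gamma(1))-\eps\quad\forall\,\gamma\in\Gamma_\Lambda,
\end{equation}
then $(F,h)\in\cL_\eps$ for some map $h$ to a Euclidean space with $\Lip h\le s$.
\end{lemma}

\begin{proof}
A geodesic space with a continuous injection into the plane has Nagata dimension at most $2$ \cite{JL}. This applies to a small closed ball of $X$ with its own length metric, which agrees with $d$ on the ball of half the radius. By the union theorem and the covering characterization of Nagata dimension \cite[\S 2]{LS}, there is therefore $C_0$ such that, for every $r>0$, we can write $X=X_1\cup X_2\cup X_3$, where each $X_j$ is a nonempty union of sets of diameter at most $C_0r$ at mutual distance at least $r$. Set
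\[
\Lambda:=(C_0+1)\big(1+8s^{-1}\diam X\big).
\]

The lengths of the dyadic polygons inscribed in $F\circ\gamma$ are continuous in $\gamma$ and increase to $\ell(F\circ\gamma)$. By compactness of $\Gamma_\Lambda$, \eqref{e:bounded} holds for one fixed dyadic partition with a uniform margin. Hence there is $\rho_0>0$ such that the inequality in Definition~\ref{d:L} holds whenever $\ell(\gamma)\le\Lambda$ and $|c-F\circ\gamma|\le\rho_0$.

For $r\le1$ put $h:=\frac s2(\dist(\cdot,X_j))_{j=1}^3$ and $\rho:=sr/16$. Let $c$ be $\rho$-close to $(F,h)\circ\gamma$; we may assume that $\ell(c)\le\diam X$. Cut $\gamma$ each time it reaches distance $(C_0+1)r$ from the previous cutting point. A complete piece which starts in $X_j$ contains a point at distance $r/2$ from $X_j$. So it contributes at least $sr/4-2\rho=sr/8$ to $\ell(c)$. It follows that the broken geodesic $\tilde\gamma$ through the cutting points and the endpoints of $\gamma$ has length at most $\Lambda$. It stays within $2(C_0+1)r$ of $\gamma$. If $r$ is small, the $\R^N$-component of $c$ is $\rho_0$-close to $F\circ\tilde\gamma$, and the required inequality follows.
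\end{proof}

\section{Extension of planar charts}

In this section $0<\beta<1$, the set $K_0\subset X$ is compact, and $f_0:K_0\to\R^2$ satisfies
\begin{equation}\label{e:f0}
\frac{d(x,y)}{1+\beta}\le|f_0(x)-f_0(y)|\le d(x,y).
\end{equation}
We assume that $A_0:=f_0(K_0)$ has positive area. Kirszbraun's theorem is not available on $X$, and the next proposition takes its place.

\begin{proposition}\label{p:ext}
There are a compact set $K_1\subset K_0$, a $(1+\beta)$-Lipschitz map $\psi:\R^2\to\R^2$ and a map $\ph$ from a neighbourhood of $K_1$ in $X$ to $\R^2$ such that:
\begin{itemize}
\item[(i)] $\ph=\psi\circ f_0$ on $K_1$;
\item[(ii)] $\lip\ph\le(1+\beta)^3$;
\item[(iii)] $\det D\psi\ge1$ on a subset of $f_0(K_1)$ of positive area.
\end{itemize}
\end{proposition}

The map $\psi$ will have rank at most one in the gaps of $f_0(K_1)$. There it is enough to extend scalar functions, which can be done without loss.

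\subsection{Collapsing a set of small area}

Preiss showed that planar sets of small area can be collapsed by Lipschitz maps close to the identity; see \cite{ACP}. We need the Euclidean Lipschitz constant to be close to $1$.

\begin{lemma}\label{l:collapse}
Let $U\subset\R^2/\Z^2$ have area $a_0\le1/2$. There is $\psi:\R^2\to\R^2$ such that $\psi-\id$ is $\Z^2$-periodic, $\Lip\psi\le\exp(8\sqrt{a_0})$, and $\det D\psi=0$ a.e.\ on $U$.
\end{lemma}

\begin{proof}
Among Lipschitz maps with $\psi-\id$ periodic and $\psi(0)=0$, minimize
\[
\log\Lip\psi+8\sqrt{a(\psi)},\qquad a(\psi):=\int_U|\det D\psi|.
\]
A minimizer exists by the weak continuity of the determinant. Both terms are nonnegative, so comparison with the identity gives the Lipschitz bound and $a:=a(\psi)\le a_0$.

Suppose that $a>0$. Let $\kappa(y)$ be the number of preimages in $U$ of a point $y$ of the torus. By the area formula $\int\kappa=a$, and $\kappa^2\ge\kappa$ since $\kappa$ is integer valued. For a smooth periodic vector field $V$, compare $\psi$ with a translate of $(\id+tV)\circ\psi$ and let $t\downarrow0$. This gives
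\[
\max_{y,\,|v|=1}v\cdot DV(y)v+\frac4{\sqrt a}\int\kappa\,\dv V\ge0.
\]
By the Hahn--Banach theorem there is a positive semidefinite matrix-valued measure $\sigma$, of total trace $1$, such that $\tau:=\sigma+4a^{-1/2}\kappa I$ is divergence free. Let $\tau_s$ and $\kappa_s$ be mollifications. The rows of $\tau_s$ are constants plus rotated gradients of periodic functions. Therefore
\[
\frac{16}a\int\kappa_s^2\le\int\det\tau_s=\det\int\tau\le\Big(\frac12+4\sqrt a\Big)^2.
\]
By Fatou's lemma the lower limit of the left side is at least $16$. This contradicts $a\le1/2$.
\end{proof}

\subsection{Curves passing over the chart}

\begin{lemma}\label{l:bridge}
Let $k,k'\in K_0$ and $s:=|f_0(k)-f_0(k')|>0$. Assume that every point of the closed disc of radius $s$ about $f_0(k)$ is within $10^{-4}s$ of $A_0$. Let $\alpha$ be a curve from a point within $s/100$ of $k$ to a point within $s/100$ of $k'$, and assume that $\alpha$ and $B(k,3s)$ lie in one coordinate disc. Then there are a point $z$ on $\alpha$ and $k''\in K_0$ such that
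\[
0<s'':=|f_0(k)-f_0(k'')|\le0.6\,s,\qquad d(z,k'')\le10^{-3}s''.
\]
\end{lemma}

\begin{proof}
We may assume $f_0(k)=0$ and $f_0(k')=(s,0)$. Draw the circle of radius $s/2$ about $0$, divided into four arcs by the coordinate axes. Join $0$ to $(\pm s/2,0)$ by radii. Join $(s,0)$ to $(0,\pm s/2)$ by following the circle of radius $s$ to $(0,\pm s)$ and then the axis. This is a drawing of $K_{3,3}$ without the edge from $0$ to $(s,0)$. Edges with no common vertex are at least $s/2$ apart.

Put $\lambda:=10^{-4}s$. Subdivide the edges with mesh at most $\lambda$, and move each node by at most $\lambda$ into $A_0$, keeping $0$ and $(s,0)$ fixed. Join the $f_0$-preimages of consecutive nodes by geodesics of $X$; these have length at most $6\lambda$. By \eqref{e:f0}, edges with no common vertex remain disjoint.

As the ninth edge take $\alpha$, extended by geodesics to $k$ and $k'$. By fact (c) it meets one of the four edges which come from the inner circle. The intersection point $z$ is within $3\lambda$ of a node $k''$ with $|s''-s/2|\le\lambda$. It is too far from $k$ and $k'$ to lie on the added geodesics.
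\end{proof}

By the density theorem and Egorov's theorem there is a compact set $A_1\subset A_0$ of positive area such that
\begin{equation}\label{e:density}
\dist(v,A_0)=o\big(\dist(v,A_1)\big)\quad\text{as }\dist(v,A_1)\to0.
\end{equation}
This remains true when $A_1$ is made smaller. So we may assume that $A_1$ lies in an open square $Q$, and that the relative area $a_0$ of $Q\setminus A_1$ satisfies $\exp(8\sqrt{a_0})\le1+\beta$. Put $K_1:=f_0^{-1}(A_1)$.

For unit vectors $e\in\R^2$ and $y\in X$ define
\[
u_e(y):=\min_{k\in K_0}\big(e\cdot f_0(k)+(1+\beta)d(y,k)\big),\qquad w_e:=\tfrac12(u_e-u_{-e}).
\]
Both are $(1+\beta)$-Lipschitz extensions of $e\cdot f_0$. Set $w:=(w_{e_1},w_{e_2})$ and $n_e:=w_e-e\cdot w$.

\begin{lemma}\label{l:tangent}
For every $\delta>0$ there is a neighbourhood of $K_1$ on which
\[
\sup_e|n_e|\le\delta\,\dist(w,A_1).
\]
\end{lemma}

\begin{proof}
Fix $0<\vartheta<10^{-4}$, and let $y$ be close to $K_1$ in terms of $\vartheta$. For each $e$ let $\gamma_e$ be a geodesic from $y$ to a minimizer in the definition of $u_e(y)$. Comparison with a nearest point of $K_0$ gives $\ell(\gamma_e)\le3\beta^{-1}\dist(y,K_0)$. Thus the whole argument takes place in a small ball about $y$.

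For $t_0>0$ put $t(z):=\vartheta\dist(z,K_1)+t_0$. Let $p$ be the first point of $\gamma_{e_1}$ with $\dist(p,K_0)\le t(p)$. Write $t:=t(p)$, and let $k\in K_0$ be nearest to $p$. We claim that
\begin{equation}\label{e:neck}
\text{every $\gamma_e$ passes within $201\,t$ of $k$.}
\end{equation}
This is clear if $p=y$. Otherwise let $p'$ be the first point of $\gamma_e$ with $\dist(p',K_0)\le t$, and let $k'\in K_0$ be nearest to it. The curve $\alpha$ from $p$ back to $y$ and on to $p'$ satisfies
\begin{equation}\label{e:high}
\dist(z,K_0)\ge\min\{t,t(z)\}\quad\text{for all $z$ on }\alpha.
\end{equation}
Suppose that $s:=|f_0(k)-f_0(k')|>100t$. We have $\dist(f_0(k),A_1)\le2t/\vartheta$. So by \eqref{e:density} the density assumption of Lemma~\ref{l:bridge} holds at $k$ for all radii between $100t$ and $s$. Apply the lemma repeatedly, each time to the part of $\alpha$ between $p$ and the point just found, until $s''\le100t$. We obtain $z$ on $\alpha$ with $\dist(z,K_0)\le t/10$ and $d(z,p)\le202t$. Then $t(z)\ge t/2$, which contradicts \eqref{e:high}. Hence $s\le100t$, and \eqref{e:neck} follows.

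Since $u_e$ decreases at rate $1+\beta$ along $\gamma_e$, \eqref{e:neck} implies
\[
0\le e\cdot f_0(k)+(1+\beta)d(y,k)-u_e(y)\le804\,t .
\]
Thus $|w_e(y)-e\cdot f_0(k)|\le402t$ for every $e$. Consequently $|w(y)-f_0(k)|\le600t$ and $|n_e(y)|\le1002t$. On the other hand
\[
\dist(w(y),A_1)\ge\tfrac12\dist(k,K_1)-600t\ge\frac{t-t_0}{2\vartheta}-601t,
\]
so that $t\le4\vartheta\dist(w(y),A_1)+2t_0$. Let $t_0\to0$. The lemma follows if $\vartheta$ was chosen small enough.
\end{proof}

\subsection{Proof of Proposition~\ref{p:ext}}

Apply Lemma~\ref{l:collapse}, rescaled to the period $Q$, with $U=Q\setminus A_1$. The mean of $\det D\psi$ over $Q$ is $1$, which gives (iii). For a.e.\ $v\in U$ we can write
\[
D\psi(v)z=(e(v)\cdot z)\,b(v),\qquad|e(v)|=1,\quad|b(v)|\le1+\beta,
\]
with $e$ and $b$ Borel. Let $\omega_r$ be a standard mollifier supported in the disc of radius $r$. For small $\delta$ and $y$ near $K_1$, write $w=w(y)$ and $r=\sqrt\delta\,\dist(w,A_1)$, and define
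\[
\ph(y):=\int\big[\psi(v)+n_{e(v)}(y)\,b(v)\big]\,\omega_r(v-w)\,dv\quad\text{if }r>0,
\]
and $\ph(y):=\psi(w)$ if $r=0$. The integration takes place inside $U$. Property (i) is clear.

Let $\Delta$ denote increments from $y$ to a point $y'\to y$. We have $|\Delta w|\le3d(y,y')$ and $|\Delta r|\le\sqrt\delta|\Delta w|$. Suppose first that $r>0$. The increment of the term containing $\psi$ is
\[
\int D\psi(v)\Delta w\;\omega_r(v-w)\,dv+O(\sqrt\delta\,|\Delta w|).
\]
In the other term the kernel changes by $O(|\Delta w|/r)$ in $L^1$, while $|n_e|\le\sqrt\delta\,r$ by Lemma~\ref{l:tangent}. Since $e\cdot\Delta w+\Delta n_e=\Delta w_e$, we find
\[
\Delta\ph=\int\Delta w_{e(v)}\,b(v)\,\omega_r(v-w)\,dv+O(\sqrt\delta\,|\Delta w|).
\]
Suppose next that $r=0$. Then $\Delta\ph=\Delta(\psi\circ w)+O(\sqrt\delta|\Delta w|)$. Moreover $n_e(y)=0$ and $|n_e(y')|\le\delta|\Delta w|$, so taking $e$ parallel to $\Delta w$ gives $(1-\delta)|\Delta w|\le(1+\beta)d(y,y')$.

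In both cases $|\Delta\ph|\le\big((1+\beta)^2+C\sqrt\delta\big)d(y,y')$ for $y'$ near $y$, with an absolute constant $C$. For small $\delta$, fact (a) gives (ii). \qed

\section{Maps of high codimension}

In this section $X$ has Euclidean tangents. We prove the following.

\begin{proposition}\label{p:high}
Let $f:X\to\R^3$ be short and $\eps,\delta>0$. For some $N$ there is $F=(F_1,F_2):X\to\R^3\times\R^N$ with $\Lip F<1$, $F\in\cL_\eps$ and $|F_1-f|<\delta$.
\end{proposition}

\subsection{Charts}

Let $\Phi$ be a short map from $X$ to a finite-dimensional normed space $W$, and let $0<\eta<1$.

\begin{definition}
A compact set $K\subset X$ is an \emph{$\eta$-chart} for $\Phi$ if there are a $3$-Lipschitz map $\ph:X\to\R^2$ with $\lip\ph\le1+\eta$ on $K$, and a linear map $L:\R^2\to W$ with $\|L\|\le1+\eta$, such that for every Lipschitz curve $\gamma$
\begin{equation}\label{e:chart}
\big\|\big((\Phi-L\ph)\circ\gamma\big)'\big\|\le\eta|\gamma'|\quad\text{a.e.\ on }\gamma^{-1}(K).
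\end{equation}
\end{definition}

Let $T$ be the set of points $x\in X$ through which pass two Lipschitz curves whose images under $\Phi$ have linearly independent derivatives there. The proof of the next lemma follows the usual proof of Moore's triod theorem \cite{Moore}.

\begin{lemma}\label{l:triod}
The set $T$ is covered by countably many compact sets $T_i$, on each of which $\lambda_i\circ\Phi$ is bi-Lipschitz for some linear map $\lambda_i:W\to\R^2$.
\end{lemma}

\begin{proof}
Put $v_1:=e_1$, $v_2:=e_2$, $v_3:=-e_1$. For $x\in T$ there are $\lambda$, in a fixed countable dense set of linear maps, and three short curves $\alpha_i:[0,r]\to X$ starting at $x$, such that $g:=\lambda\circ\Phi$ satisfies
\[
|g(\alpha_i(t))-g(x)-tv_i|\le t/4 .
\]
Let $x'$ be a point with the same $\lambda$ and curves $\alpha'_j$. If $\alpha_i(s)=\alpha_j'(t)$ with $i\ne j$, then
\begin{equation}\label{e:triod}
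|g(x)-g(x')|\ge|sv_i-tv_j|-\frac{s+t}4\ge\frac{s+t}4\ge\frac{d(x,x')}4.
\end{equation}
In particular the three curves at $x$ meet only at $x$.

From a fixed countable family choose a closed coordinate disc $D$ which contains $x$ in its interior and none of the points $\alpha_i(r)$. Stop the curves when they first reach $\de D$. From a countable family choose disjoint closed arcs $I_i\subset\de D$ containing their endpoints.

Suppose that $x$ and $x'$ have the same data $\lambda,D,I_1,I_2,I_3$. Extend their curves along $I_i$ to the midpoint of $I_i$, and join the three midpoints outside $D$ to a further point. This is a map of $K_{3,3}$ to the plane. By fact (c), some $\alpha_i$ meets some $\alpha'_j$ with $i\ne j$. So $|g(x)-g(x')|\ge d(x,x')/4$ on the set of points with these data, and hence on its closure.
\end{proof}

\begin{lemma}\label{l:charts}
Let $\mu$ be a finite Borel measure on $X$. Every Borel set of positive measure contains an $\eta$-chart of positive measure.
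\end{lemma}

\begin{proof}
\noindent{\bf Step 1: sets with tangent lines.} Let $K$ be compact with $\mu(K)>0$. Suppose that $\cD\subset\Gamma_1\times(0,1)$ is a Borel set of pairs $(\gamma,t)$ for which $\gamma(t)\in K$ and $(\Phi\circ\gamma)'(t)$ exists, with two properties:
\begin{itemize}
\item for every $\gamma$, we have $(\gamma,t)\in\cD$ for a.e.\ $t\in\gamma^{-1}(K)$;
\item for every $x$, the vectors $(\Phi\circ\gamma)'(t)$ with $(\gamma,t)\in\cD$ and $\gamma(t)=x$ lie on one line through $0$.
\end{itemize}
Then $K$ contains an $\eta$-chart of positive measure. Indeed, let $\{v_j\}$ be a finite $\eta/2$-net in the unit sphere of $W$, and let $\xi_j$ be functionals with $\|\xi_j\|=\xi_j(v_j)=1$. Let $B_j$ be the set of points $\gamma(t)$, $(\gamma,t)\in\cD$, for which $u=(\Phi\circ\gamma)'(t)$ satisfies $\|u-\xi_j(u)v_j\|>\eta\|u\|$. These sets are analytic and have empty intersection. So some $K\setminus B_j$ contains a compact set of positive measure. It is a chart, with $\ph=(\xi_j\circ\Phi,0)$ and $L(a,b)=av_j$.

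\medskip
\noindent{\bf Step 2: the singular part.} Step 1 applies to compact sets disjoint from $T$. By Lemma~\ref{l:triod} we may therefore work in a compact set $K$ of positive measure on which some $g=\lambda\circ\Phi$ is bi-Lipschitz. Shrinking $K$, we may assume either that $g(K)$ has zero area, or that $g_\#(\mu|_K)$ has the same null sets as area on $g(K)$.

In the first case we use a theorem of Alberti, Cs\"ornyei and Preiss \cite[\S 4]{ACP}: a planar null set carries a Borel line field to which every Lipschitz curve is tangent at almost every time it spends in the set. Let $\cD$ consist of the pairs such that $t$ is a density point of $\gamma^{-1}(K)$, $(\Phi\circ\gamma)'(t)$ exists, and $(g\circ\gamma)'(t)$ lies in this field. For such a pair, $(g\circ\gamma)'(t)=0$ implies $(\Phi\circ\gamma)'(t)=0$. For two pairs at the same point with $(g\circ\gamma_2)'(t_2)=a\,(g\circ\gamma_1)'(t_1)\ne0$, choose $h\to0$ such that $\gamma_1(t_1+ah)$ and $\gamma_2(t_2+h)$ lie in $K$. These points are at distance $o(h)$, so $(\Phi\circ\gamma_2)'(t_2)=a\,(\Phi\circ\gamma_1)'(t_1)$. Thus Step 1 applies again.

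\medskip
\noindent{\bf Step 3: the absolutely continuous part.} In the second case choose $\beta>0$ with $(1+\beta)^3\le1+\eta$. Up to a null set, $K$ is a countable union of pieces which are bi-Lipschitz to subsets of normed planes, with constant as close to $1$ as we wish \cite[Lemma 4]{Kirchheim}. Since $X$ has Euclidean tangents, these norms can be taken Euclidean. So there are $K_0\subset K$ and $f_0$ as in \eqref{e:f0}. Take $K_1,\psi,\ph$ from Proposition~\ref{p:ext}, and write $\Phi=H\circ f_0$ on $K_0$ with $H:\R^2\to W$ Lipschitz.

At a.e.\ point $a$ of the set in (iii), the maps $H$ and $\psi$ are differentiable, and $DH(a)$ and $D\psi(a)^{-1}$ have norm at most $1+\beta$. Choose a compact set $A_2$ of such points, of positive area, on which $DH\,D\psi^{-1}$ is within $\beta$ of one of its values $L$. Then $\|L\|\le(1+\beta)^2$ and $\|D(H-L\psi)\|\le\beta(1+\beta)\le\eta$ at every point of $A_2$. This gives \eqref{e:chart} on $f_0^{-1}(A_2)$. We may take this set inside a small open ball on which $\ph$ is $2$-Lipschitz. Extending the components of $\ph$ from the ball by McShane's theorem makes $\ph$ globally $3$-Lipschitz.
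\end{proof}

\subsection{Flattening}

The following construction is standard; compare \cite{Bate}.

\begin{lemma}\label{l:flat}
Let $K\subset X$ be compact and $h:X\to\R$ be $L_0$-Lipschitz, with $0<\eta\le L_0$. Suppose that $|(h\circ\gamma)'|\le\eta|\gamma'|$ a.e.\ on $\gamma^{-1}(K)$ for every Lipschitz curve $\gamma$. Then $h$ is a uniform limit of $L_0$-Lipschitz functions $h_j$ with $\lip h_j\le\eta$ on $K$.
\end{lemma}

\begin{proof}
Put $q_j:=\min\{L_0,\eta+j\dist(\cdot,K)\}$ and
\[
h_j(x):=\inf\Big\{h(\gamma(0))+\int_\gamma q_j\,ds:\ \gamma(1)=x\Big\}.
\]
Then $h_j\le h_{j+1}\le h$ and $\lip h_j\le q_j$. For fixed $x$, almost minimizing curves have bounded length, because $q_j\ge\eta$. Parametrized with constant speed, they have a subsequence converging to a curve $\gamma$. By lower semicontinuity and monotone convergence,
\[
\lim_jh_j(x)\ge h(\gamma(0))+\int_\gamma\sup_jq_j\,ds\ge h(x).
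\]
The convergence is uniform since the functions are equi-Lipschitz.
\end{proof}

\subsection{Proof of Proposition~\ref{p:high}}

Let $s>0$ be small and take $\Lambda=\Lambda(\eps,s)$ from Lemma~\ref{l:bounded}. Let $\cF$ be the class of Lipschitz maps $F=(F_1,F_2):X\to\R^3\times\R^N$, with $N$ arbitrary, such that $|F_1-f|<\delta/2$. On the compact space $Y:=X\sqcup\Gamma_\Lambda$ consider the bounded upper semicontinuous function
\[
D_F(x):=(\lip F(x))^2-1,\qquad D_F(\gamma):=d(\gamma(0),\gamma(1))-\ell(F\circ\gamma).
\]
It suffices to find $F\in\cF$ with $D_F<s$ on $Y$. Indeed, if $s$ is small in terms of $\eps$, $\delta$, $\diam X$ and $\sup|f|$, then $(1-2s)F$ has Lipschitz constant less than $1-s$, satisfies \eqref{e:bounded}, and has first component within $\delta$ of $f$. Lemma~\ref{l:bounded} then completes the proof.

\medskip
\noindent{\bf Step 1: convexity.} Given $F,\tilde F\in\cF$ and $0\le t\le1$, the map
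\[
F^t:=\Big(tF_1+(1-t)\tilde F_1,\ \sqrt{t(1-t)}\,(F_1-\tilde F_1),\ \sqrt t\,F_2,\ \sqrt{1-t}\,\tilde F_2\Big)
\]
belongs to $\cF$. Its increments satisfy $|\Delta F^t|^2=t|\Delta F|^2+(1-t)|\Delta\tilde F|^2$. Using the concavity of the square root for the lengths, we get $D_{F^t}\le tD_F+(1-t)D_{\tilde F}$. Hence the continuous functions on $Y$ which majorize some $D_F$ form a convex set. Suppose that none of them is everywhere less than $s$. The Hahn--Banach theorem then gives a probability measure $m$ on $Y$ for which all of them have integral at least $s$. By upper semicontinuity,
\begin{equation}\label{e:dual}
\int D_F\,dm\ge s\quad\forall\,F\in\cF.
\end{equation}

\medskip
\noindent{\bf Step 2: spirals on a chart.} Fix a small $\eta>0$. Let $g_1,\dots,g_n$ be the distance functions from the points of an $\eta$-net in $X$. Put $\Phi:=(f,g_1,\dots,g_n)$, with values in $\R^3\times\R^n$ normed by $\|(v,a)\|=\max\{|v|,|a_1|,\dots,|a_n|\}$. Then $\Phi$ is short and
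\begin{equation}\label{e:net}
d(x,y)\le\|\Phi(x)-\Phi(y)\|+2\eta.
\end{equation}
Let $K$ be an $\eta$-chart for $\Phi$, with data $\ph,L$. Let $L_1$ be the $\R^3$-component of $L$ and $B:=((1+\eta)^2I-L_1^TL_1)^{1/2}$. By Lemma~\ref{l:flat}, $f-L_1\ph$ is approximated uniformly by maps $R$ with $\Lip R\le C$ and $\lip R\le2\eta$ on $K$. Here and below $C$ is an absolute constant. Put
\begin{gather*}
\sigma_k(z):=k^{-1}(\cos kz_1,\sin kz_1,\cos kz_2,\sin kz_2),\\
F^K:=\big(L_1\ph+R,\ \sigma_k(B\ph)\big).
\end{gather*}
The map $F^K$ is $C$-Lipschitz and can be made arbitrarily close to $(f,0)$. The map $z\mapsto(L_1z,\sigma_k(Bz))$ multiplies all lengths by $1+\eta$. Together with \eqref{e:chart}, this gives
\begin{equation}\label{e:good}
\begin{aligned}
\lip F^K&\le1+C\eta&&\text{on }K,\\
|(F^K\circ\gamma)'|&\ge\|(\Phi\circ\gamma)'\|-3\eta|\gamma'|&&\text{a.e.\ on }\gamma^{-1}(K).
\end{aligned}
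\end{equation}

\medskip
\noindent{\bf Step 3: patching.} Let $\mu$ be the sum of $m|_X$ and the image of $m|_{\Gamma_\Lambda}\otimes dt$ under $(\gamma,t)\mapsto\gamma(t)$. By Lemma~\ref{l:charts} and exhaustion, there are finitely many disjoint $\eta$-charts $K_j$ with $\mu(X\setminus\bigcup K_j)<\eta$. Fix Lipschitz functions $\chi_j:X\to[0,1]$ with disjoint supports, equal to $1$ near $K_j$, and set
\[
F:=(f,0)+\sum_j\chi_j\big(F^{K_j}-(f,0)\big).
\]
If the maps $F^{K_j}$ are close enough to $(f,0)$, then $F\in\cF$ and $\Lip F\le C$. By \eqref{e:good}, $\int_XD_F\,dm\le C\eta$. By \eqref{e:net} and \eqref{e:good}, for $\gamma\in\Gamma_\Lambda$,
\[
D_F(\gamma)\le2\eta+3\eta\Lambda+\Lambda\,\big|\{t:\gamma(t)\notin\textstyle\bigcup K_j\}\big|.
\]
Hence $\int D_F\,dm\le C(1+\Lambda)\eta$. For small $\eta$ this contradicts \eqref{e:dual}. \qed

\section{Factorization through smooth surfaces}

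We now prove Theorem~\ref{t:factor}. We rely on three known results.

\begin{itemize}
\item[(A)] (Creutz and Romney \cite[Theorems 1.1 and 1.2]{CR}) A length surface whose boundary is empty or piecewise geodesic is a finite union of non-overlapping convex triangles of arbitrarily small diameter. A triangle is a closed disc bounded by three geodesics. It is convex if any two of its points are joined by a geodesic inside it.
\item[(B)] (Tutte \cite{Tutte}, Floater \cite{Floater}) Consider a triangulated disc in which no interior edge joins two boundary vertices, and a map to $\R^2$ which is affine on the triangles. Suppose that the boundary is mapped homeomorphically onto the boundary of a convex polygon. Suppose also that the value at each interior vertex is a convex combination, with positive weights, of the values at its neighbours. Then the map is a homeomorphism onto the polygon.
\item[(C)] A metric on a closed surface which induces its topology, and is a uniform limit of polyhedral metrics of uniformly bounded total absolute curvature, has bounded integral curvature \cite{AZ}. If it has no peak points (points of total angle zero), then for every $\eta>0$ it is $(1+\eta)$-bi-Lipschitz to a polyhedral surface \cite[Lemma 6]{Burago05}.
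\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:factor}]
\noindent{\bf Step 1: straightening on a graph.} Decompose $X$ by (A) into triangles $T$ of diameter less than $\rho/4$. Only finitely many points lie in three triangles, since $K_{3,n}$ does not embed in $X$ for large $n$. So the boundaries form a finite graph, which we subdivide into geodesic edges.

We claim that, after changing $F$ by less than $\rho/4$, keeping $\Lip F<1$, and subdividing further, the following holds on each edge $E$:
\begin{equation}\label{e:straight}
F|_E\text{ is an affine function of }\lambda_E,
\end{equation}
where $\lambda_E:E\to[0,1]$ is a monotone Lipschitz surjection, constant near the endpoints.

First make $F$ constant near the vertices, by fact (b). Let $\gamma:[0,l]\to X$ be an edge, parametrized by arc length, and put $t(x):=\min\{l,d(x,\gamma(0))\}$. Choose $a>0$ such that $F\circ\gamma$ is constant on $[0,2a]$ and on $[l-2a,l]$, and let $E':=\gamma([a,l-a])$. Let $P$ be a fine polygonal interpolation of $F\circ\gamma$, with $2a$ and $l-2a$ among the nodes, slightly reparametrized so as to be constant near each node. We may assume $\Lip P\le\Lip F+\eta<1$. Replace $F$ by
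\[
F+\chi\big(\dist(\cdot,E')\big)\,(P\circ t-F),
\]
where $\chi$ is a logarithmic cut-off. We take its support so small that the modifications for different edges are disjoint and do not meet other edges. Since
\[
|P\circ t-F|\le\sup|P-F\circ\gamma|+2\dist(\cdot,E'),
\]
the Lipschitz constant increases by at most $3\eta+\sup|\chi'|\sup|P-F\circ\gamma|$. This is as small as we wish. The new map equals $P$ along $\gamma$. Declaring the nodes to be vertices proves the claim.

For each $T$ let $\Pi_T\subset\R^2$ be a regular polygon with one side, of length $b$, for each edge of $\de T$. Map the edges onto the sides by means of the $\lambda_E$. This map is locally Lipschitz, hence Lipschitz, on $\de T$. Extend it to a Lipschitz map $\theta_T:T\to\R^2$. By scaling, we can fix $b$ so small that for some $L<1$
\[
\Lip\big((F,\theta_T)|_T\big)<L\quad\text{for all }T.
\]
Glue the polygons along corresponding sides. The result is a polyhedral surface $(\Sigma,d_0)$.

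\medskip
\noindent{\bf Step 2: discrete minimization.} For $m\in\mathbb N$, decompose each $T$ by (A) into small triangles of diameter at most $1/m$. Join any two corners of these by a geodesic in $T$. We can arrange that all these curves form a finite graph: when a new geodesic meets an earlier one, we let it follow the earlier one up to their last common point. Choose a triangulation of $X$ which has this graph as a subcomplex. After a barycentric subdivision, no interior edge of any $T$ joins two vertices of $\de T$.

For every edge $xy$ of the triangulation of $T$, the map $\Psi=(F,\theta_T)$ satisfies
\begin{equation}\label{e:edge}
|\Psi(x)-\Psi(y)|<L\,d(x,y).
\end{equation}
These finitely many inequalities persist if, in the boundary values, each $\lambda_E$ is replaced by a nearby strictly monotone function. Keep these new boundary values fixed, and minimize
\[
-\sum_{xy}\log\big(L^2d(x,y)^2-|\Psi(x)-\Psi(y)|^2\big)
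\]
over the values of $\Psi$ at the interior vertices, subject to \eqref{e:edge}. The admissible set is open and bounded, and the function tends to infinity at its boundary. So there is a minimizer $(F_m,\theta_m)$, which we extend affinely over the triangles of the triangulation.

The first order conditions say that the value at each interior vertex is a convex combination, with positive weights, of the values at its neighbours. By (B), $\theta_m$ maps $T$ homeomorphically onto $\Pi_T$. We thus obtain a homeomorphism $\theta_m:X\to\Sigma$. By the maximum principle $F_m(T)$ lies in the convex hull of $F(\de T)$, so $|F_m-F|\le\rho/4$.

\medskip
\noindent{\bf Step 3: slope and curvature.} The map $G_m:=F_m\circ\theta_m^{-1}$ is piecewise affine. By \eqref{e:straight} it is affine on each side of $\Pi_T$, and there it does not depend on $m$. Hence there is $s_0>0$, independent of $m$, with the following property: for every linear map $A:\R^N\to\R^2$ with $\|A\|\le s_0$, the map $\theta_m+AF_m$ takes $\de T$ homeomorphically onto the boundary of a convex polygon. By (B), $I+A\,DG_m$ is invertible on every triangle, for all such $A$. This forces $\|DG_m\|<1/s_0$.

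Let $d_m$ be the polyhedral metric on $\Sigma$ induced by the graphs of $G_m$ over the polygons. Then $G_m$ is short for $d_m$, and $d_0\le d_m\le C_1d_0$ with $C_1$ independent of $m$.

At a vertex inside a polygon, a positive combination of the edge vectors of the graph vanishes. Their directions therefore form a closed spherical polygon which lies in no open hemisphere, and so has length at least $2\pi$. At a vertex in the interior of a side, two edges point in opposite directions, so the angle in each of the two adjacent polygons is at least $\pi$. Thus $d_m$ can have positive curvature only at the corners of the polygons, whose number is fixed. By the Gauss--Bonnet formula, the total absolute curvature of $d_m$ is bounded independently of $m$.

\medskip
\noindent{\bf Step 4: passage to the limit.} Summing \eqref{e:edge} along the chosen geodesics gives $d_m(\theta_m(x),\theta_m(y))\le L\,d(x,y)$ for any two corners $x,y$ of small triangles in $T$. The boundary of a small triangle has length at most $3/m$. By \eqref{e:edge} and the maximum principle, the image of the triangle under $\theta_m$ has $d_0$-diameter at most $3/m$. Therefore
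\[
d_m(\theta_m(x),\theta_m(y))\le L\,d(x,y)+O(1/m)\quad\forall\,x,y\in T.
\]
Along a subsequence, $d_m$, $\theta_m$ and $G_m$ converge uniformly to $d_\infty$, $\theta_\infty$ and $G_\infty$. The map $G_\infty$ is short for $d_\infty$, and $G_\infty\circ\theta_\infty$ is within $\rho/2$ of the original $F$. The near-homeomorphism $\theta_\infty:X\to(\Sigma,d_\infty)$ is $L$-Lipschitz on each set of a finite closed cover of a geodesic space, and hence on $X$.

\medskip
\noindent{\bf Step 5: smoothing.} By (C), $d_\infty$ has bounded integral curvature. It has no peak points: at such a point small circles of radius $r$ have length $o(r)$, which is excluded by $d_0\le d_\infty\le C_1d_0$. So we may replace $(\Sigma,d_\infty)$ by a polyhedral surface, at the cost of a factor $1+\eta$ in both Lipschitz constants.

Make $G_\infty$ constant near the cone points, by fact (b). Rescaling the angle gives a bi-Lipschitz chart at each cone point, and so a smooth structure. Choose a smooth Riemannian metric which is not larger than the polyhedral one, and differs from it only inside the discs where $G_\infty$ is constant. This increases neither Lipschitz constant. Finally smooth $G_\infty$ by convolution in charts and a partition of unity. All the losses are arbitrarily small. Since $L<1$, multiplying the metric by a suitable constant makes both maps short.
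\end{proof}

\section{Removal of self-intersections}

In the next proposition it is essential that $\delta$ does not depend on the metric of $S$.

\begin{proposition}\label{p:embed}
Let $M\subset\R^3$ be a smooth closed surface and $\eta>0$. There is $\delta>0$ with the following property. Let $S$ be a Riemannian surface, $h:S\to M$ a homeomorphism and $f:S\to\R^3$ a smooth short map with $|f-h|<\delta$. Then there is a smooth embedding $E:S\to\R^3$ with $\Lip E\le1+\eta$ and $|E-h|<\eta$.
\end{proposition}

We remove the folds of one coordinate of $f$ by discarding part of its variation. The folds of the other coordinate are then separated in the normal direction.

\subsection{Functions on an annulus}

\begin{lemma}\label{l:annulus}
Let $A=S^1\times[0,1]$ and let $\tau$ be the second coordinate. Let $u:A\to[0,1]$ be smooth, with $u=\tau$ near $\de A$ and $0<u<1$ in the interior. Then there are a compact set $J\subset[0,1]$ of arbitrarily small measure and a diffeomorphism $\theta$ of $A$ such that
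\[
\tau\circ\theta=u\quad\text{on }\{\tau\circ\theta\notin J\}.
\]
Moreover $\theta$ is the identity near $\de A$ and is homotopic to the identity relative to $\de A$.
\end{lemma}

\begin{proof}
A regular level $\{u=t\}$ separates the two boundary circles, so it contains a noncontractible circle. Let $C_t$ be the lowest one. If $t<t'$ are regular values, the same argument in the annulus below $C_{t'}$ shows that $C_t$ lies below $C_{t'}$.

By Sard's theorem there are finitely many disjoint closed intervals $I_j$ of regular values which cover $0$ and $1$, and such that the closure $J$ of their complement has small measure. The circles $C_t$, $t\in I_j$, foliate an annulus $A_j$. These annuli are disjoint, and they are ordered like the intervals. The regions between them are annuli as well. So there is a diffeomorphism $\theta$, equal to the identity near $\de A$, which maps $A_j$ onto $S^1\times I_j$ with $\tau\circ\theta=u$. Composing with a power of a Dehn twist which preserves $\tau$ corrects its homotopy class.
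\end{proof}

\subsection{Proof of Proposition~\ref{p:embed}}

It is enough to obtain the conclusions with a fixed multiple of $\eta$. Approximate $h$ by a diffeomorphism and use it to identify $S$ with $M$. Norms of differentials always refer to the metric of $S$ in the source of $f$ and of its modifications, and otherwise to the metric induced by $\R^3$. Composing with the nearest point projection, we may assume that $f:M\to M$ is $O(\delta)$-close to the identity and $|df|\le1+O(\delta)$.

\medskip
\noindent{\bf Step 1: choice of constants.} Fix a Morse function $\tau$ on $M$. Let $Z^t$ be the local flow of $Z:=\nabla\tau/|\nabla\tau|^2$. Let $Y^t$ be the flow of $\nabla\tau$ rotated by a right angle; it preserves $\tau$.

Take normal coordinates at the critical points and a logarithmic cut-off $\chi$ of small support. For $0<\kappa<1$, the formula
\[
\Psi_\kappa(x):=\big(1-(1-\kappa)\chi(|x|)\big)x
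\]
defines a diffeomorphism of $M$ which moves points by less than $\eta$ and has $|d\Psi_\kappa|\le1+\eta$. Let $B_j$ be the $jr$-neighbourhood of the critical set. We fix $r<\eta$, independent of $\kappa$, such that $|d\Psi_\kappa|\le2\kappa$ on $B_6$.

Next choose $w>0$ so small that gradient segments along which $\tau$ varies by at most $5w$ have diameter less than $r/4$, and that $|dZ^t|\le1+\eta$ outside $B_3$ for $|t|\le5w$. Choose a finite subdivision $\{a_i\}$ of $\tau(M)$, of mesh less than $w$, containing the critical values. Choose $w'$ such that the intervals $[a_i-w',a_i+w']$ are disjoint and their union $I$ has measure less than $w$. We call the sets $\{|\tau-a_i|\le w'/2\}$ \emph{strips}. The closure of their complement is a finite union of annuli $A$, on which $\tau$ has no critical points.

Finally, $\delta$ is taken small in terms of all these choices.

\medskip
\noindent{\bf Step 2: unfolding one coordinate.} Interpolating in normal coordinates, we get a smooth map $f_0$, still $O(\delta)$-close to the identity, with $f_0=\id$ on $B_4$ and $f_0=f$ on a neighbourhood of $M\setminus B_5$. Put
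\[
u:=\tau+\chi_1(\tau)\,(\tau\circ f_0-\tau),
\]
where $0\le\chi_1\le1$ vanishes within $2w'/3$ of the $a_i$ and equals $1$ beyond distance $3w'/4$. For small $\delta$ we have $u=\tau\circ f_0$ wherever $u\notin I$, and $u$ satisfies the assumptions of Lemma~\ref{l:annulus} on each annulus $A$. The lemma gives a diffeomorphism $\theta$ of $M$, equal to the identity near the strips, and a compact set $J\supset I$ of measure less than $2w$, such that
\begin{equation}\label{e:Omega}
\tau\circ\theta=\tau\circ f_0\quad\text{on the open set }\Omega:=\{\tau\circ\theta\notin J\}.
\end{equation}
Define
\[
f_1(x):=Z^{\tau(\theta(x))-\tau(f_0(x))}(f_0(x)).
\]
On the strips the time is $O(\delta)$, and it is zero in $B_4$, where we read $f_1(x)=x$. For $x\in A$ the flow takes place in a slightly larger annulus without critical points, and $f_1(x)\in A$. So $f_1$ is well defined and smooth, and $\tau\circ f_1=\tau\circ\theta$.

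We claim that there is a smooth function $c:M\to\R$ with
\begin{equation}\label{e:c}
f_1(x)=Y^{c(x)}(\theta(x)).
\end{equation}
Near the strips, $f_1(x)$ is $O(\delta)$-close to $x=\theta(x)$ and on the same level. There we take $c=0$ in $B_4$ and the unique small solution elsewhere. On $A$ the level circles are periodic orbits of $Y$, so $c$ is determined modulo the period. Use an angular coordinate on $A$ which is constant along $Z$. The angle of $f_1(x)$ is that of $f_0(x)$, hence close to that of $x$. Since $\theta$ is homotopic to the identity relative to $\de A$, the difference of the angles of $f_1$ and $\theta$ has a real lift which is small near both boundary circles. This lift defines the required extension of $c$ to $A$.

\medskip
\noindent{\bf Step 3: restoring the Lipschitz bound.} For small $\kappa>0$ choose a diffeomorphism $\beta$ of $\R$ with
\[
0<\beta'\le1,\qquad\beta'\le\kappa\text{ on }J,\qquad|\beta-\id|\le3w.
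\]
Let $b_s$, $0\le s\le1$, be the vector field generating the isotopy $(1-s)\id+s\beta$; then $|b_s|\le3w$. Let $\zeta:M\to[0,1]$ be smooth, equal to $0$ on $B_1$ and to $1$ outside $B_2$. The time-one map $\Theta$ of the field $\zeta\,b_s(\tau)Z$ is a diffeomorphism of $M$ which moves points by less than $r/4$. Outside $B_3$ it is given by $\Theta(y)=Z^{\beta(\tau(y))-\tau(y)}(y)$.

For $x\notin B_5$, the map $f_2:=\Theta\circ f_1$ therefore satisfies $f_2(x)=Z^t(f(x))$, where $t=\beta(\tau(\theta(x)))-\tau(f(x))$ and $|t|\le5w$. Hence
\[
df_2=dZ^t\big(df-Z\,d(\tau\circ f)+Z\,d(\beta\circ\tau\circ\theta)\big).
\]
Note that $Z\,d\tau$ is the orthogonal projection onto the direction of $\nabla\tau$. On $\Omega$, by \eqref{e:Omega}, the expression in brackets is $df$ with its component in this direction multiplied by $\beta'\le1$. Outside $\Omega$ this component is replaced by a term of size $O(\kappa)$, with a constant which may depend on $S$ and $\theta$. So for small $\kappa$ we have $|df_2|\le1+3\eta$ outside $B_5$.

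Moreover $f_2(B_5)\subset B_6$. Thus, for $\kappa'$ small enough, $f_3:=\Psi_{\kappa'}\circ f_2$ satisfies $|df_3|\le(1+\eta)(1+3\eta)$ everywhere. It moves points by less than $2\eta$.

\medskip
\noindent{\bf Step 4: separating the sheets.} Let $\nu$ be a unit normal field of $M$, and put
\[
E:=f_3+a\,c\,(\nu\circ f_3)
\]
with $a>0$ small. In tubular coordinates, $E(x)$ determines $f_3(x)$ and $c(x)$ smoothly. By \eqref{e:c},
\[
x=\theta^{-1}\circ Y^{-c(x)}\circ\Theta^{-1}\circ\Psi_{\kappa'}^{-1}(f_3(x)).
\]
So $E$ has a smooth left inverse and is an embedding. As $a\to0$ it converges to $f_3$ in $C^1$, which gives the two estimates. \qed

\section{Typical embeddings}

\subsection{Proof of Theorem~\ref{t:typical}}

Theorem~\ref{t:factor} with $F=0$ gives a short near-homeomorphism of $X$ onto a smooth orientable Riemannian surface. This surface has a smooth short embedding in $\R^3$, so $\cA\ne\emptyset$.

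Let $\mathcal U_\eps$ be the set of maps in $\overline{\cA}\cap\cL_{2\eps}$ such that any two points at distance at least $2\eps$ have different images. It is open in the complete space $\overline{\cA}$, and every map in $\bigcap_k\mathcal U_{1/k}$ is an isometric embedding. By Baire's theorem it remains to approximate a given $f\in\cA$ by maps in $\mathcal U_\eps$.

\medskip
\noindent{\bf Step 1: a Riemannian approximation.} Let $M=f(X)$ and let $\eta>0$ be small. Take $\delta\le\eta$ from Proposition~\ref{p:embed}. Proposition~\ref{p:high} gives $F=(F_1,F_2)\in\cL_\eps$ with $\Lip F<1$ and $|F_1-f|<\delta/2$. Let $\rho<\delta/2$ be as in Definition~\ref{d:L}, and take $S$, $\pi$ and $G=(G_1,G_2)$ from Theorem~\ref{t:factor}.

Let $h_1:X\to S$ be a homeomorphism so close to $\pi$ that $|G\circ h_1-F|<\rho$. If $\alpha$ is a geodesic of $S$ from $h_1(x)$ to $h_1(y)$, then $G\circ\alpha$ is $\rho$-close to $F\circ h_1^{-1}\circ\alpha$. Hence $\ell(\alpha)\ge\ell(G\circ\alpha)\ge d(x,y)-\eps$. Letting $h_1\to\pi$, we obtain
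\begin{equation}\label{e:almost}
d_S(\pi(x),\pi(y))\ge d(x,y)-\eps\quad\forall\,x,y\in X.
\end{equation}

\medskip
\noindent{\bf Step 2: embedding it.} If $h_2:X\to M$ is a homeomorphism close enough to $f$, then $|G_1-h_2\circ h_1^{-1}|<\delta$. So Proposition~\ref{p:embed} applies to $G_1$ and gives an embedding $E$. The embedding $E/(1+2\eta)$ is strictly short. By the Nash--Kuiper theorem \cite{Nash,Kuiper} it is a uniform limit of $C^1$ isometric embeddings. Smoothing and rescaling one of these, we obtain a smooth embedding $\iota:S\to\R^3$ with
\[
(1-\eta)|v|\le|d\iota(v)|\le|v|\quad\text{for all }v\in TS,\qquad|\iota\circ\pi-f|\le C\eta,
\]
where $C$ depends only on $\sup|f|$.

The map $\tilde f:=\iota\circ\pi$ belongs to $\cA$. By \eqref{e:almost} its fibres have diameter at most $\eps$. Let $c$ be $\rho'$-close to $\tilde f\circ\gamma$, with $\rho'$ small in terms of $\iota$. Projecting $c$ onto the smooth surface $\iota(S)$ and using \eqref{e:almost}, we find
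\[
(1+O(\rho'))\,\ell(c)\ge(1-\eta)\big(d(\gamma(0),\gamma(1))-\eps\big)-O(\rho').
\]
If $\eta\diam X<\eps/2$, this shows that $\tilde f\in\cL_{2\eps}$. Thus $\tilde f\in\mathcal U_\eps$. \qed

\subsection{Proof of Theorem~\ref{t:main}}\label{ss:end}

Clearly (c) implies (b).

Let $f$ be a map as in (b). It is short. Let $A\subset\R^2$ be compact and $g:A\to X$ Lipschitz. Then $f\circ g$ is the restriction of a Lipschitz map from $\R^2$ to a Hilbert space, so it is differentiable a.e. Fix $v\in\R^2$. On each line parallel to $v$, extend $g$ to a Lipschitz curve by filling the gaps with geodesics. The map $f$ preserves the speed of this curve a.e. By Fubini's theorem,
\[
\md g(a)(v)=|D(f\circ g)(a)v|\quad\text{for a.e. }a\in A.
\]
Letting $v$ range over a countable dense set, we obtain (a).

For closed $X$, Theorem~\ref{t:typical} shows that (a) implies (c). If $X$ has a boundary, form its double. Define the distance between points $x,y$ in different copies to be $\min_{z\in\de X}(d(x,z)+d(z,y))$. This gives a closed orientable length surface, which is the union of two isometric copies of $X$. The domain of a Lipschitz map into it is the union of two compact sets, each mapped into one copy. So the double has Euclidean tangents. An isometric embedding of the double in $\R^3$ restricts to one of $X$. \qed

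\end{document}
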